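# Straightening linkless graphs with a three-dimensional Tutte theorem

Claude

*Autonomous unpublished manuscript*

## 1. Results

Embeddings are piecewise linear, in R³ ⊂ S³. A *panel* for a cycle is a disc bounded by it whose interior misses the graph. An embedding is *flat* if every cycle has a panel; it then contains no nontrivial knot or link. A graph is *linkless* if it has an embedding with no nontrivial link.

**Previous work.** In 1983 Sachs [Sa] conjectured that every linkless simple graph has a straight-line linkless embedding. This is the spatial analogue of Fáry's theorem.

- Robertson, Seymour and Thomas [RST2] proved that linkless graphs have flat embeddings, with no control on straightness.
- Stanfield [St] published an argument that every flat embedding can be straightened. Naimi [N] gave a counterexample to a step of that argument in March 2026. I know of no repair, and nothing from [St] is used here.
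- Alexa [A] extended Tutte's barycentric embedding theorem [T] to certain tetrahedral meshes with no K₆ or K₃,₃,₁ minor. The proof needs the mesh.

Call a straight-line embedding *clean* if its vertices, edges and filled triangles form a geometric simplicial complex. A clique is *exposed* if some affine function vanishes on it and is positive at all other vertices.

**Theorem 1.** Every flat embedding of a simple graph is ambient isotopic to a clean straight-line embedding, in which any one prescribed vertex, edge or triangle is exposed. In particular, Sachs' conjecture is true.

**Theorem 2.** Let G be 4-connected and linkless, and let K ≅ K₄ be a subgraph with G−K connected. Place K at the corners of a tetrahedron, and make every other vertex a convex combination of its neighbours, with arbitrary positive weights. The result is a clean flat embedding.

The cleanness and exposure in Theorem 1, and all of Theorem 2, go beyond the statement claimed in [St].

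**Method.** Mattman, Naimi, Pavelescu and Pavelescu [MNPP] glue linkless pieces along a clique and show that one added edge can force knots. Their Section 6 shows that even an edge drawn inside a panel can create a trefoil. Similar operations appear below, where that example rules out relying on linking numbers alone. Lemma 4 shows that one cohomology class is the only obstruction to adding an edge in a panel. This proves that barycentric embeddings are flat, and clique sums then assemble the pieces.

The degree argument in Section 4 is inspired by Lovász and Schrijver [LS]. The rerouting in Section 5 follows ideas of Tutte [T] and of Curran and Yu [CY].

## 2. Tools

N(X) denotes the set of neighbours of X outside X. Facts (F1)–(F3) are from [RST2].

**(F1)** The following are equivalent: G has a flat embedding; G has an embedding with all linking numbers zero; G has no minor in the Petersen family. That family includes K₃,₃,₁ and the Petersen graph.

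**(F2)** An embedding φ is flat if and only if the complement of every subgraph has free fundamental group. For a nonloop edge e, it is flat if and only if φ−e and φ/e are both flat.

**(F3)** A planar graph has one flat embedding up to isotopy. A 4-connected graph has at most one up to isotopy and reflection.

**(F4)** (Böhme [B]) In a flat embedding, cycles whose pairwise intersections are connected or empty have panels with disjoint interiors.

The proof adds panels one at a time, by innermost-circle and outermost-arc surgery on the new panel. So earlier panels may be prescribed. The same surgery shows that the panel of a nonseparating triangle is unique up to isotopy.

**(F5)** If a cycle C has a panel and φ−e is flat for all e ∈ C, then φ is flat.

Indeed, for a subgraph H ⊇ C, cutting along the panel gives π₁(S³−H) ≅ ℤ ∗ π₁(S³−(H−e)). Now apply (F2).

**(F6)** [RS] Suppose a graph has at least four cyclically ordered terminals, and every nonempty set of nonterminals has at least four neighbours. Then either it has two disjoint paths with alternating terminal ends and no internal terminals, or it can be drawn in a disc with the terminals in order on the boundary.

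**(F7)** [RST1, §3] If F is a triangle in a 4-connected nonplanar graph G, then G−F contains two disjoint connected sets, each adjacent to all three vertices of F.

The *deleted product* of a graph is the union of all products of two disjoint closed cells. Put γ(p,q) = (p−q)/|p−q|. Through γ, an embedding maps the deleted product to S². The pullback of the generator of H²(S²;ℝ) is the *Gauss class*, or Wu invariant, of the embedding.

The Gauss class determines all linking numbers and changes sign under reflection. It is nonzero for nonplanar graphs, since γ has odd degree on K₅ and K₃,₃. Equality of Gauss classes passes to subgraphs. It also passes to contractions, by stretching the merged vertex back over the contracted edge.

## 3. Adding an edge in a panel

A *chord diagram* is an embedding of a cycle F with chords, in which F bounds a horizontal convex region and the chords project to simple arcs in that region. Two arcs cross once if their ends alternate, and otherwise have disjoint interiors.

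Write S³−F = (open disc) × ℝ/ℤ. A *book* places each chord e, as such an arc, at its own level a_e ∈ [0,1). It is a chord diagram in which e passes over f exactly when a_e > a_f.

Every flat embedding of a cycle with chords is a book, with any given panel of F at level 0. Indeed, a chord forms two cycles with F. By (F4) their panels form a new disc that is bounded by F and contains the chord. Repeat this in the balls between the discs already built.

**Lemma 3.** A chord diagram ψ with the Gauss class of a flat embedding φ is flat.

*Proof.* Make φ a book with the same projection, and assume some chords cross. Let [e>f] be 1 if e passes over f and 0 otherwise. For crossing chords put o(e,f) = [e>f]_ψ − [e>f]_φ. Orient the chords, and let sgn(e,f) be +1 if e crosses f from left to right and −1 otherwise.

Count preimages of the vertical direction. Up to sign, the difference of the Gauss classes is represented by c(e×f) = sgn(e,f)o(e,f), with c = 0 on other cells. Thus c = δn.

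Exchanging the factors negates c, so we may assume that it negates n. The deleted product of F is a homotopy circle, and the exchange acts trivially on its cohomology. Hence n is exact there, and we may assume it vanishes there.

For an edge g of F, the equation δn(g×f) = 0 now shows that n(v×f) is constant as v runs along either side of the chord f. Let t_f be the right value minus the left value. Evaluating δn on e×f gives

o(e,f) = t_f − t_e.

We may take the t_e to be integers. A directed cycle of overcrossings in ψ would therefore also be one in φ, which is impossible. So ψ is a book, with levels a′_e.

Move each level linearly from a_e to a′_e+t_e. For crossing chords, the quantity a_f−a_e+[e>f]_φ starts and ends in (0,1), so the chords never meet. This is an isotopy from φ to ψ. ∎

**Lemma 4.** Let ψ have the Gauss class of a flat embedding. Suppose ψ−e is flat, and e is a chord of a cycle F, drawn in a panel Δ for F in ψ−e. Then ψ is flat.

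*Proof.* Induct on the number of edges. If a nonloop edge has an end off F, then deleting or contracting it preserves the hypotheses, and (F2) applies. A loop has a panel avoiding the interior of Δ by (F4), and (F5) applies.

Otherwise all edges outside F are chords. Then ψ−e is a book with Δ at level 0. So ψ is a book, and Lemma 3 applies. ∎

## 4. The barycentric theorem

Let G be 4-connected and linkless. A subdivision K of K₄ has four *corners*, six *lines* and four *faces*. Draw it on the edges of a solid tetrahedron P, with the subdivision vertices in generic positions. Let rk denote affine rank, so that rk P = 4.

Call K a *frame* if the following hold.

- **(K1)** Z = V(G)−V(K) is nonempty and connected.
- **(K2)** J = G[V(K)] consists of K and chords. Either the chords all join one corner to subdivision vertices of the opposite face, or there is one chord, joining subdivision vertices of adjacent lines.
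- **(K3)** A corner whose three lines are single edges has a neighbour in Z.

Degrees in G are at least four. So all vertices of a frame except possibly one corner have neighbours in Z, and rk N(Z) = 4. The frame is *good* if also:

- **(K4)** |N(X)∩Z| + rk(N(X)∩K) ≥ 4 for every nonempty X ⊆ Z.

Draw the chords straight in ∂P. The graph J is a subdivided wheel or prism, so by (F4) its faces have panels forming a sphere. Since Z is connected, G has a flat embedding that is the identity on J and puts everything else in the interior of P. Call such an embedding *adapted*.

For v ∈ Z choose weights Q(v,w) ≥ 0 on its neighbours, summing to 1. Require K to be reachable from every vertex along positive weights. The equations

ψ_Q(v) = Σ_w Q(v,w)ψ_Q(w)

then define a straight-line map that fixes K and depends continuously on Q. Call Q *positive* if all these weights are positive.

**Theorem 5.** For a good frame and positive Q, the map ψ_Q is a clean flat embedding. It has the Gauss class of any adapted embedding.

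Theorem 2 follows, since its K is a good frame.

### 4.1 Two lemmas

**Lemma 6.** Let ∅ ≠ X ⊆ Z. There are four disjoint paths in G−X from N(X) to affinely independent vertices of K, each meeting K only at its end. If |X| ≥ 4, there are also four such paths in G starting in X.

*Proof.* Suppose not. Matroid intersection and Menger's theorem give T ⊆ Z and Λ ⊆ V(K), with |T| + rk Λ ≤ 3, such that T∪Λ meets every path of the relevant kind. The vertices reachable from X−T avoiding T∪Λ then violate (K4). ∎

**Lemma 7.** Identify a graph containing J with a flat embedding that is the identity on J and otherwise lies in the interior of P. Let Ω be a compact polyhedron with continuous maps x,y to the graph, θ to S², and s<t to ℝ. Assume:

1. The planes θ·p = s and θ·p = t meet the interior of P.
2. For each ω ∈ Ω there are paths in the graph from x(ω) to K∩{θ·p ≥ t}, and from y(ω) to K∩{θ·p ≤ s}.
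3. Near each ω₀, these paths lie respectively in disjoint compact subpolyhedra A and B of the graph. Moreover A∩J lies strictly above, and B∩J strictly below, the plane θ·p = (s+t)/2 belonging to ω₀.

Then γ(x,y) and θ induce the same map on H₂(Ω).

*Proof.* Choose x′(ω) and y′(ω) continuously in the caps ∂P∩{θ·p ≥ t} and ∂P∩{θ·p ≤ s}. For example, follow ±θ from the centroids of the two plane sections. Since θ·(x′−y′) > 0, the map γ(x′,y′) is homotopic to θ.

Extend the paths within the caps to x′ and y′. Enlarge A and B by disjoint caps so that, locally, they still contain the paths.

A cap is a disc meeting J in a connected set. So 1-cycles of A and B are homologous, within A and B, to disjoint 1-cycles of the graph, and they have linking number zero. Mayer–Vietoris gives H₁(P−A) ≅ H₁(S³−A). By Alexander duality, every 1-cycle of B therefore bounds in P−A.

Triangulate Ω finely. Build a chain homotopy D from y to y′ as follows.

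- On a vertex, D is the chosen path.
- On an edge, D is a 2-chain in P filling the resulting loop. Choose it to avoid x(τ) and the x-paths of the vertices of τ, for every simplex τ containing the edge.
- On a triangle τ we obtain a 2-cycle in P. It misses the paths joining the x-images of the vertices of τ to ∂P. So it bounds a 3-chain avoiding those three points.

Use the Alexander–Whitney diagonal on a 2-cycle of Ω. The products x(front face) × D(back face) avoid the diagonal of R³×R³, and give a homology from (x,y) to (x,y′). The symmetric argument replaces x by x′. ∎

### 4.2 The map is a clean embedding

It suffices to show that disjoint cliques C₁, C₂ of size at most three have disjoint convex hulls. Suppose some point is a positive convex combination of each.

Every vertex of Z is a positive combination of all of N(Z), so it lies in the interior of P. The cliques of J span a simplicial complex in ∂P. Hence both C₁ and C₂ meet Z.

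Add a vertex x joined to C₁ and a vertex y joined to C₂. Let Q(x,·) and Q(y,·) be the coefficients of the two combinations. Drawing x and y beside their cliques, or in their panels, creates no nonzero linking number. So the enlarged graph has an adapted embedding.

Define g(x) = 1, g(y) = −1, and

g(v) = Σ_u g(u)Q(u,v) for v ∈ Z,  μ(k) = Σ_u g(u)Q(u,k) for k ∈ V(K).

Here u ranges over Z∪{x,y}. The system for g is invertible because K is reachable. The barycentric equations give

Σ_k μ(k)h(k) = 0 for every affine function h.  (1)

Let U = {g>0} and D = {g<0}. The set U is connected. Otherwise, summing the equation for g over a component not containing x would give Σg < Σg, since some weight leaves that component. Likewise D is connected.

A vertex of Z with g = 0 that is adjacent to one of U, D is adjacent to both. The same holds for a vertex of K with μ = 0.

The set X = (U∪D)∩Z is nonempty, because C₁ meets Z. Take the four paths from N(X) given by Lemma 6. Let N_U consist of the neighbours of U in K and the ends of those paths that are nontrivial. Define N_D likewise. Then N_U∪N_D has rank four.

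Suppose an affine h is ≤ 0 on N_U and ≥ 0 on N_D. Every term of (1) is then ≤ 0, so h vanishes where μ ≠ 0. The remaining points of N_U∪N_D lie in both sets. Thus h = 0.

Consequently max_{N_U} θ·k > min_{N_D} θ·k for every θ ∈ S². Let s<t trisect the interval between these values, and apply Lemma 7 with Ω = S² and x,y constant. For A take U with its connections to the vertices of N_U above the middle plane. For B take D with its connections to the vertices of N_D below it.

The lemma says that a constant map has degree one, a contradiction.

So every positive Q gives a clean embedding. The positive weights form a convex set, so **all these embeddings are isotopic**.

### 4.3 The Gauss class

Let φ be adapted and let ψ = ψ_Q. For (p,q) in the deleted product, put x = φ(p), y = φ(q) and θ = γ(ψp,ψq). Let s,t trisect [θ·ψq, θ·ψp].

By the maximum principle, p has a path to K along which θ·ψ never decreases. Likewise q has one along which it never increases. Apply Lemma 7 with A = φ{θ·ψ ≥ t} and B = φ{θ·ψ ≤ s}. It shows that φ and ψ have the same Gauss class. In particular, all linking numbers in ψ vanish.

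### 4.4 Flatness

We show by induction that every H with K ⊆ H ⊆ G is flat. The case H = K is clear. Call the edges outside K *inner*. We may assume that H−e is flat for every inner edge e, and that H has minimum degree at least two.

By (F2), it suffices to prove H/T flat for some forest T of inner edges. So either of the following suffices.

- **(a)** Some cycle of inner edges has a panel in some H/T. Here use (F5).
- **(b)** Some disc bounded by a face F of K meets H exactly in F and one path of inner edges with distinct ends on F. Here contract the path to one edge and use Lemma 4.

By §4.2 we may choose Q to suit H.

**Case 1: H contains a chord of K.** Push the face containing it off any other chords. This gives (b).

**Case 2: H−K contains a cycle C.** Choose C to maximize the component M of G−C containing K. Then N(M) ⊆ C and |N(M)| ≥ 3.

We claim H−M = C. Vertices of H outside M∪C have degree at least two in H−M. So any further edge of H−M yields either a cycle meeting C at most once, or a path outside C joining two of its vertices. In both cases some cycle of H−M omits a vertex of N(M). This contradicts maximality.

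If C is a triangle, cleanness gives (a). Otherwise Lemma 6 gives four disjoint paths from C to affinely independent vertices of K. Let them leave C along edges v_i u_i, with v₁,…,v₄ in cyclic order.

For u ∈ M, run the random walk Q from u until it hits K or C. Let ū be its mean endpoint, conditioned on hitting K. Fix positive weights off C, concentrated enough along the four paths that ū₁,…,ū₄ are affinely independent.

On C, define weights Q_ε by making its edges symmetric springs. Give the arcs v₂v₃ and v₄v₁ total resistance ε, and the other two arcs total resistance ε². Add a pull of fixed strength from each v_i towards u_i, and no other weights.

The four arcs are straight. As ε → 0, the cycle shrinks to a point q = Σβ_iū_i. The positive barycentric coordinates β_i can be chosen freely by scaling the pulls. An edge from C to u ∈ M has limiting direction ū−q. Put f_i = β_i(ū_i−q). Force balance shows:

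- the two long arcs have length of order ε and limiting direction f₁+f₂;
- the two short arcs have length of order ε² and limiting directions f₁−f₂ and f₃−f₄.

For generic β, no vector ū−q is parallel to any of these three directions. To see this, note that f₁±f₂ is parallel to the line from q to a point of the line ū₁ū₂ depending only on β₁:β₂. Choose that point different from every ū. Then q need only avoid finitely many lines in a plane. The argument for f₃−f₄ is the same. Generically q also lies on no segment between points ū, so edges within M stay away from q.

Take ε small, and take a positive Q much closer to Q_ε. Choose the resistances so that the internal vertices of the long arcs have distinct limiting positions along their common direction. Add subdivision points so that, in that direction, the points p_j alternate between the two arcs. After a generic perturbation, the triangles p_{j−1}p_jp_{j+1} form a strip between the arcs.

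An edge leaving C at p_j could enter the triangle with middle vertex p_j only by going on to hit its opposite side. That is impossible in an embedding. It misses the other triangles, being transverse to a strip of width O(ε²).

Surround each short arc by a ball of radius ε^{3/2}. All edges leaving the arc are transverse to it, so H meets the ball in an unknotted tree. After contracting the arc, this tree is a cone. Cut the strip off at the two balls and cone off its ends. This gives (a).

**Case 3: Cases 1 and 2 fail, and some face F has an ear in H.** An *ear* is a path with nonempty interior in Z and both ends on F. The ends may coincide.

Choose an ear ρ maximizing the component M of G−F−ρ that contains K−F. Put E = N(M)−F. This set is nonempty, since G−F is connected. By maximality, every ear in H−M contains E.

Treat each edge from Z to F as ending at its own leaf. Then the part of H−M outside F is a forest. All its leaves are on F, and every path between leaves contains E. So it is a subdivided star S with at least two legs, centred at some v ∈ E.

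If two legs have the same end, choose those two and call the end x = y. Otherwise choose legs with ends x,y such that the open segment xy contains no other end. Let ρ now denote the union of the chosen legs.

Let u ∈ M be a neighbour of v. Change the weights on S−F so that all legs are straight and

ψ(v) = (1−ε)(x+y)/2 + εψ(u).

Measure height from the plane of F. All vertices of M have height bounded below independently of ε, while S has height O(ε). So each edge from F∪S to M rises with slope bounded below. Fix a small ε, and then perturb the weights to positive ones.

*Suppose x = y.* Take a thin convex ball around the segment xv, with v as its unique highest point. Legs not ending at x meet it only at v. Cut the ball just below v.

Apart from the two edges of F at x, the part of H in the truncated ball is a tree growing monotonically upwards from x. It is therefore unknotted. Contract all but the last edge of each leg from x to v. The tree becomes a cone, so two of the remaining parallel edges bound a panel. This gives (a).

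*Suppose x ≠ y.* Take points v′,v″ in the plane of F, on opposite sides of xy and within O(ε) of its midpoint. Consider the pyramid with base xv′yv″ and apex v. Its ridge ρ divides its roof into two halves. Perturb the roof along with ρ.

Edges from ρ to M rise away from the roof, and the other legs meet it only at v. The only other edges that can cross it start at vertices of F in the open segment xy. Each of these crosses it exactly once.

If there are such edges, then xy lies along F. Two of them cannot cross different halves. If they did, we could close them up through M and the open segment xy. The resulting cycle would have linking number ±1 with ρ∪(F−xy), contradicting §4.3.

So one half of the roof meets H only in ρ. Its lower boundary lies in one of the two discs that F bounds in the plane together with ∞. Push that disc up along this half until it contains ρ. This gives (b).

**Case 4: none of the above.** No tree of H−K has two edges to a common face. So each tree, with its edges to K, is a path joining subdivision vertices of opposite lines. Choose weights making these paths nearly straight.

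By genericity, limiting segments with different pairs of ends have disjoint interiors. If several paths have the same ends, they form a monotone braid pinched at both ends. Two of them then bound a panel, giving (a).

Otherwise H is isotopic to its straight limit. All three pairs of opposite lines cannot be joined, since that would give a subdivided Petersen graph. Name the corners so that no path joins ad to bc, and project a,b,d,c to the corners of a square. After suppressing vertices of degree two on the chords, H is a chord diagram on the cycle abdc. Lemma 3 applies.

This proves Theorem 5. ∎

## 5. Finding a good frame

Let G be 4-connected, linkless and nonplanar. Fix a *root* R, which is a triangle, or an edge lying in no triangle.

A *reducible piece* is a set W of at least two vertices, disjoint from R, such that:

- W has exactly four neighbours u,z,v,z′, called its terminals;
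- the edges meeting W can be drawn in a disc with u,z,v,z′ in order on the boundary;
- no triangle consists of a vertex of W and two opposite terminals.

**Proposition 8.** If there is no reducible piece, then G has a good frame with R in a face. If R is a triangle, there are two such frames whose adapted embeddings, for a fixed placement of R on P, are mirror images up to isotopy.

### 5.1 Rerouting

**Lemma 9.** Assume there is no reducible piece. Let L₀ be a path, not using an edge of R, that avoids two vertices a,b. Put G⁺ = G+ab, and let B₀ be the block of G⁺−L₀ containing ab. Suppose each vertex of R is in B₀ or is an end of L₀.

Then there is a path L with the same ends, avoiding B₀ and the edges of R, such that G⁺−L is a single block. It is induced, except for a possible root edge joining its ends.

*Proof.* Choose L to maximize first the block B ⊇ B₀, then the component containing B. Subject to this, take L shortest, so that it is induced as stated.

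The *span* of a connected set outside L is the open interval of L between its extreme neighbours on L. We can reroute L through the set, freeing its span.

Suppose G⁺−L has other components. Take a maximal interval formed by their overlapping spans. Its ends do not separate G, so some internal vertex is adjacent to the component of B. Rerouting around that vertex enlarges the component, a contradiction.

Thus each component X of G−L−B has exactly one neighbour z(X) in B, and at least three on L. Suppose there is such a component.

Let O(X) be the set of vertices of B joined to the span of X by an edge, or through a component other than X. Then |O(X)| ≤ 1. Otherwise rerouting through X frees a path between two vertices of B, enlarging the block.

Take a maximal interval I formed by overlapping spans, with ends u,v. Let W consist of its internal vertices and the components whose spans lie in it.

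If X and X′ have overlapping inclusion-maximal spans, each has a neighbour in the other's span. Hence O(X) = {z(X′)} and O(X′) = {z(X)}. So the set {z(X)}∪O(X) is the same for all maximal spans in I. By 4-connectivity it has two elements z,z′, and N(W) = {u,v,z,z′}.

Disjoint u–v and z–z′ paths through W would enlarge B. So (F6) draws the piece in a disc. No vertex of W is adjacent to both z and z′, since |O(X)| ≤ 1. Also uv can be an edge only if it is the root edge, which lies in no triangle. So W is reducible, a contradiction. ∎

### 5.2 A first frame

If R is a triangle, put F = R. Otherwise apply Lemma 9 to a path joining the ends of R and avoiding some edge ab. This gives an induced cycle F through R such that G−F is a block. In both cases each vertex of F has at least two neighbours off F.

Write N_F(X) = N(X)∩F. Call a partition (Y,Z) of G−F into connected sets *crossing* if:

- both parts have at least three neighbours on F; and
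- N_F(Y) is not collinear when F is drawn as a convex polygon whose extreme points are exactly N_F(Z).

For a triangle, (F7) gives a crossing partition. Otherwise (F6) gives a partition in which Y is adjacent to t₁,t₃ and Z to t₂,t₄, for some t₁,…,t₄ in cyclic order.

While one part, say Z, has only two neighbours on F, move into it an adjacent non-cut vertex of Y. There are at least two candidates, since G−F is a block. The vertices t₁,t₃ remain adjacent to Y. One of the candidates also preserves a third neighbour of Y, if there is one. So we reach a crossing partition.

Now shrink Y to be inclusion-minimal subject to crossing. Note that enlarging Z preserves non-collinearity.

**Every vertex of Y has a neighbour in Z.** Let S be the set of those that do, and suppose X is a component of Y−S. For s ∈ S, minimality makes the F-neighbours of each component of Y−s collinear. So r = rk N_F(X) ≤ 2. Extend N_F(X) to rank three using 3−r points of N_F(Y).

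Each s ∈ N(X)∩S lies on every path through Y from X to one of these points. A shortest such path contains only one neighbour of X in Y. So distinct vertices s need distinct points, and |N(X)∩S| ≤ 3−r.

If |N_F(X)| = r, then X has at most three neighbours. Otherwise r = 2, F is not a triangle, and G−F has a cut vertex. Both are impossible.

Consequently every proper connected subset of Y has connected complement in G−F, and minimality applies to it. There are three cases.

*Y is one vertex.* Three of its edges to F give K. The others are chords from a corner.

*Y has at least three non-cut vertices.* Each non-cut vertex s has a neighbour t_s outside the affine hull of N_F(Y−s). These points are affinely independent, so there are exactly three. Each N_F(Y−s) lies on the line through the other two. It follows that the three edges st_s are the only edges from Y to F.

A connected graph with exactly three non-cut vertices is a subdivided claw, or a triangle with pendant paths. So F∪Y is a subdivided K₄ or prism.

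*Y is a path y₁…y_k with k ≥ 2.* Partition N_F(Y) into A, B and C. Here A consists of the vertices whose only neighbour in Y is y₁, and B of those whose only neighbour is y_k. The sets A∪C and B∪C are collinear. So A and B are nonempty and |C| ≤ 1. Vertices of A∪B have neighbours in Z, so they are extreme points. Hence |A|,|B| ≤ 2.

Suppose C = {c}. If |A| = 2, then c lies between the points of A, so it has no neighbour in Z and at least two in Y. The initial subpath ending at the first neighbour of c then contradicts minimality. So |A| = |B| = 1. Take a neighbour of c in Y as the fourth corner. All chords start at c, and non-collinearity gives (K3).

Suppose C is empty. Then F∪Y is a subdivided K₄, prism or K₃,₃. In the last case all six branch vertices have neighbours in Z, giving a K₃,₃,₁ minor.

In every possible case we have a frame K with face F.

### 5.3 Making the frame good

Let a,b,c be the corners on F, and w the fourth corner. Let L be the line wc, and B₀ the block of (G+ab)−L containing ab.

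We first show K−L ⊆ B₀. Otherwise a component X outside B₀ contains a subdivision vertex on a line from a, say, to L. Its only neighbour z in B₀ lies on that line. The subdivision vertex has a neighbour in Z, so Z ⊆ X. But Z has a neighbour off the face awc, and that vertex is joined to b in K−L−z. This is a contradiction.

So all components outside B₀ lie in Z. Their neighbours in B₀ also lie in Z, since rk N(Z) = 4. Therefore Z₀ = Z∩B₀ is nonempty and connected.

If there are such components, replace L by the path L′ of Lemma 9. We check that the result is a frame.

- No new chord appears, so (K2) holds.
- The corners w,c are nonadjacent, and a,b keep their neighbours in Z₀. So (K3) holds.
- A component off the new frame that misses Z₀ has neighbours outside L′ only through old chords from the interior of L. By (K2), these reach at most one vertex. This is impossible, since (G+ab)−L′ is a block. So (K1) holds.

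Do this for all three lines at w. The block property of a line depends only on that line and the corners, so later steps preserve it.

Suppose X violates (K4). Since Z is connected, rk N(Z) = 4 and G is 4-connected, N(X) must consist of vertices of one line and one vertex of Z. For a line at w, this contradicts the block property. For a line of F, either the line has only two vertices or G−F is a block, and both exclude X. So the frame is good.

### 5.4 Both mirror classes

Let F be a triangle. Run §5.2 starting from (Y,Z), and again from (Z,Y). This gives frames K₁,K₂ with K₁−F and K₂−F disjoint.

Contract these two sets to vertices w₁,w₂, forming a K₅ minor. In one adapted embedding w₂ lies inside the tetrahedron abcw₁. In the other their roles are exchanged. These flat embeddings of K₅ are mirror images.

Rerouting does not change the mirror class. The vertices a,b,c stay adjacent to Z throughout, because a corner of F that carries chords has a single-edge line to w. At a rerouting step, contract Z₀ to z. Contract the interior of L, together with the components outside B₀, to m.

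This gives a K₃,₃ minor with parts {a,b,m} and {c,w,z}. For both the old and the new frame, m lies on the line wc and z lies inside P. So the minor has the same flat embedding in both. By (F3), Proposition 8 follows. ∎

## 6. Proof of Theorem 1

We prove the following by induction on the number of vertices.

> Let φ be a flat embedding of a simple graph G, and R a clique with one to three vertices. If R is a triangle, fix a panel Δ for it and a side of Δ. Then φ is isotopic to a clean straight-line embedding with R exposed. In the triangle case, Δ becomes conv R and the chosen side faces outwards.

Faces of an exposed simplex are exposed. So we may enlarge R to a triangle or a maximal clique.

If G is complete on at most four vertices, use a simplex. If G is 4-connected and planar, use a convex polytope given by Steinitz's theorem. By (F3), this realization or its mirror image works.

### Step 1: separators

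Suppose G has a minimum separator S with |S| ≤ 3. If |S| = 3 and R is a separating triangle, take S = R.

Contract a component B of G−S to a vertex b, and fix one edge bs for each s ∈ S. Draw each missing edge ss′ alongside the path sbs′. By (F4) there are disjoint panels for the loops at b, the 2-cycles containing a fixed edge, and the triangles bss′. Thicken their union and undo the contraction. We obtain a ball τ_B that contains B, has the clique S on its boundary, and otherwise misses the rest of the graph.

The graphs on the two sides of ∂τ_B, each including the clique S, are flat. Each comes from a flat minor by replacing a claw on S with the nearby clique, and this preserves flatness by (F2) and (F5). For the inner graph, get the claw by contracting another component. It is unknotted outside τ_B, because the two claws form a flat planar graph.

The case S = ∅ is now immediate. Otherwise name the two graphs G₁ ⊇ R and G₂ as follows.

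- If |S| ≤ 2, take B disjoint from R and τ_B disjoint from the interior of Δ. Let G₂ be the inner graph.
- If |S| = 3 and S ≠ R, take B to contain R−S, and let G₁ be the inner graph. The triangle R, if it is one, is nonseparating, so its panel is unique.
- If S = R is a triangle, build all the balls at once, avoiding the interior of Δ. They occur in cyclic order around R. Let G₁ be the graph in the ball next to Δ on the chosen side.

Now G₂ lies in a ball τ meeting G₁ only in the clique S. Up to isotopy relative to G₁, such a ball is unique. It is a thickened vertex, edge or panel, and in the last case G₁−S is connected. For |S| ≤ 2 the isotopy can also fix Δ.

Straighten G₁ by induction. Choose a thin tetrahedron τ′ with S as a face, meeting the simplicial complex of G₁ only in conv S. To get one, put its other vertices near a generic point close to the barycentre of S. Choose that point so that R stays exposed.

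Straighten G₂ with root S, using a panel in ∂τ when |S| = 3. Let f expose S. Extend S to an affine basis with barycentric coordinates λ₁,…,λ₄. For large generic C, the functions λ_i+Cf are independent and positive at all vertices of G₂−S. Used as homogeneous barycentric coordinates on τ′, they define a projective map carrying G₂ into τ′ and matching S.

We can make this map preserve orientation. If |S| ≤ 2, reorder the other vertices of τ′. If |S| = 3, choose the appropriate outward side for G₂.

The union is clean and exposes R. It is isotopic to φ because τ and τ′ correspond. Finally, delete the added edges.

### Step 2: reducible pieces

Now G is 4-connected and nonplanar. Suppose it has a reducible piece W. Let Π be the plane graph formed by the edges meeting W.

**The piece lies in a disc.** Each component of W is adjacent to all four terminals, so planarity makes W connected. For s ∈ W, each component of W−s is adjacent to at least three terminals. This has two consequences.

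- By Menger's theorem, Π contains disjoint paths realizing each of the two noncrossing pairings of the terminals.
- Π is 2-connected after removing its terminals of degree one.

Its bounded faces meet in connected or empty sets, since otherwise G has a 2-cut. By (F4) their panels form a disc. Extend it slightly to a disc containing Π and meeting the rest of G only at the terminals, which lie on its boundary.

**Triangulating.** Draw the cycle uzvz′ on that boundary, replacing any existing edges of this cycle. Triangulate the disc without new vertices. Call the resulting simple graph G″ ⊇ G.

A cycle inside the disc links no other cycle. Any other two disjoint cycles use at most two maximal paths in the disc. These can be replaced by paths of Π without changing the link. So G″ is linkless.

By (F3), G″ has a flat embedding φ″ restricting to φ. Contract W to a vertex m, so that the disc becomes a wheel. The resulting smaller graph G′ is nonplanar. Indeed, in a plane drawing the four triangles at m would be faces, and G would be planar.

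Straighten φ″/W by induction, and perturb it to general position.

**Reinserting the piece.** Let d₁,…,d₄ be the vectors from m to the terminals, in cyclic order. We claim some vector n has det(n,d_i,d_{i+1}) > 0 for all i.

If not, Gordan's theorem gives a nontrivial nonnegative dependence among the vectors d_i×d_{i+1}. Take scalar products with the d_j. These show that in the dependence Σα_id_i = 0 we have α₁α₃ < 0 and α₂α₄ < 0. Two opposite triangles at m then intersect beyond m, contradicting cleanness.

So the wheel projects injectively along n.

The triangulation of the disc reduces to the wheel by contracting edges inside W that lie in no separating triangle. If there are separating triangles, take an edge at a vertex inside an innermost one. Each contraction can be undone in a straight-line plane drawing: move the two ends slightly apart, along a line separating their two common neighbours.

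Thus the triangulation can be drawn in the projected quadrilateral, with W arbitrarily near the image of m. Lift W to points near m.

The new disc lies in the thin lens swept out by the wheel as m moves slightly along n. This lens meets the simplices not containing m only in its rim. So the new disc is isotopic to the old one relative to those simplices.

Every triangle of G meeting W is a face of this disc, by 4-connectivity and the definition of a reducible piece. So the embedding of G is clean, and R remains exposed.

**The result is flat.** In G″, use (F2) on the edges at interior vertices of the disc, and (F5) on innermost loops and pairs of parallel edges. This reduces flatness to the case where the disc contains at most one diagonal. That embedding is a minor of the flat wheel embedding.

By (F3), the new embedding is isotopic to φ″ or its mirror image. Contracting W gives φ″/W, whose Gauss class is nonzero. So it is isotopic to φ″.

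### Step 3: no reducible piece

Proposition 8 and Theorem 5 give a clean flat straight-line embedding with R in a face of P.

If R is an edge, push its two ends slightly out of that face to expose it. By (F3), the result or its reflection is isotopic to φ.

If R is a triangle, place P so that the chosen side faces outwards. One of the two frames of Proposition 8 gives the isotopy class of φ. The panel of R is unique, so Δ becomes conv R. ∎

## References

[A] M. Alexa, *Tutte embeddings of tetrahedral meshes*, arXiv:2212.00452.

[B] T. Böhme, *On spatial representations of graphs*, in Contemporary Methods in Graph Theory (1990), 151–167.

[CY] S. Curran and X. Yu, *Nonseparating cycles in 4-connected graphs*, SIAM J. Discrete Math. 16 (2003).

[LS] L. Lovász and A. Schrijver, *A Borsuk theorem for antipodal links and a spectral characterization of linklessly embeddable graphs*, Proc. Amer. Math. Soc. 126 (1998), 1275–1285.

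[MNPP] T. Mattman, R. Naimi, A. Pavelescu and E. Pavelescu, *Intrinsically knotted graphs with linklessly embeddable simple minors*, arXiv:2111.08859.

[N] R. Naimi, *A gap in Stanfield's proof of Sachs' linear linkless embedding conjecture*, arXiv:2603.10066.

[RS] N. Robertson and P. Seymour, *Graph minors IX. Disjoint crossed paths*, J. Combin. Theory Ser. B 49 (1990).

[RST1] N. Robertson, P. Seymour and R. Thomas, *Hadwiger's conjecture for K₆-free graphs*, Combinatorica 13 (1993), 279–361.

[RST2] N. Robertson, P. Seymour and R. Thomas, *Sachs' linkless embedding conjecture*, J. Combin. Theory Ser. B 64 (1995), 185–227. The statements are collected in arXiv:math/9301216.

[Sa] H. Sachs, *On a spatial analogue of Kuratowski's theorem on planar graphs—an open problem*, Lecture Notes in Math. 1018 (1983), 230–241.

[St] L. Stanfield, *Linear linkless embeddings: proof of a conjecture by Sachs*, Algebr. Geom. Topol. 25 (2025), 4585–4598.

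[T] W. T. Tutte, *How to draw a graph*, Proc. London Math. Soc. 13 (1963).
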